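\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\tTheta}{\widetilde\Theta}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sat}{\operatorname{sat}}
\newcommand{\Fas}{\mathcal F_{\mathrm{AS}}}
\newcommand{\Fis}{\mathcal F_{\mathrm{IS}}}
\newcommand{\Bits}{\mathfrak B}

\title{Near-Optimal Communication Complexity of\\ Linear Systems and Nonconvex Finite Sums}
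\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to logarithmic factors, how many bits $n$ parties must exchange to optimize a finite sum on $\R^d$ when each party holds one component. For linear systems with condition number $\kappa\gtrsim\sqrt n$, every randomized protocol with expected relative error $\eps$ needs $\Omega(d\,n^{3/4}\sqrt\kappa\log(1/\eps))$ bits, provided that $d$ exceeds $n^{-1/4}\sqrt\kappa$ by a logarithmic factor. Messages, local computation, and the number of rounds are unrestricted. For two parties the components are strongly convex, so accelerated gradient descent is optimal among all protocols up to the word length. For approximate local minima of nonconvex sums with $L$-smooth components, $\rho$-Lipschitz Hessians, and initial gap $\Delta$, the high-accuracy complexity in large dimension is $\tTheta(d\,n^{3/4}L^{1/2}\rho^{1/4}\Delta\eps^{-7/4})$ bits, even if each party evaluates all derivatives of its component at $\exp(d^{1/20})$ points for free. The proofs show that certain expected determinants attached to a short protocol are close to low-degree polynomials.
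\end{abstract}

\section{Introduction}
Suppose that $n$ parties want to minimize
\[
 f(x)=\frac1n\sum_{i=1}^nf_i(x),\qquad x\in\R^d,
\]
and that only party $i$ has access to $f_i$. When the components are quadratic and $f$ is strongly convex, this is a linear system. When $f$ is nonconvex with a $\rho$-Lipschitz Hessian, the goal is an approximate local minimum:
\begin{equation}\label{eq:target}
 \norm{\nabla f(\hat x)}\le\eps,\qquad \lambda_{\min}(\nabla^2f(\hat x))\ge-\sqrt{\rho\eps}.
\end{equation}

Katyusha~X~\cite{katx} solves the linear system with $O((n+n^{3/4}\sqrt\kappa)\log(1/\eps))$ component gradients. At high accuracy, FastCubic~\cite{fastcubic} reaches \eqref{eq:target} with $\tO(n^{3/4}L^{1/2}\rho^{1/4}\Delta\eps^{-7/4})$ component gradients and Hessian--vector products, and Zhou~\cite{zhou} proved that this number of calls is necessary under averaged smoothness. Each call moves $d$ numbers. An oracle lower bound does not show that so much information has to move. A party can invert its Hessian, solve a local subproblem, or send a sketch, and the parties can exchange single bits over many rounds. The classical lower bound for arbitrary protocols is only of order $d\log(1/\eps)$~\cite{tl}, the cost of writing down the answer.

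In this paper, we show that no protocol saves more than logarithmic factors. Linear systems require $\Omega(d\,n^{3/4}\sqrt\kappa\log(1/\eps))$ bits (Theorem~\ref{thm:linear}). In particular, two parties with positive definite matrices $H_1,H_2$ need $\Omega(d\sqrt\kappa\log(1/\eps))$ bits to solve $(H_1+H_2)x=b$. The bound holds essentially until it becomes cheaper to send the matrices (Theorem~\ref{thm:match}). For approximate local minima with black-box components, we obtain $d$ times the oracle complexity of~\cite{zhou} in both of its accuracy regimes, with individually smooth components (Theorem~\ref{thm:nonconvex}).

The main obstacle is that a solution $x$ and the vectors $\nabla f_i(x)$ form a certificate of only $\tO(nd)$ bits. Hence there are large product sets of inputs with a common solution, and bounding the size of such sets cannot give the factor $\sqrt\kappa$. We instead correlate the output with one coefficient of an adjugate matrix. This coefficient is a bilinear form in the $k\times k$ minors of two private rotations. Minors of order $k$ vanish on matrices of rank below $k$, and we prove that biasing them costs $\Omega(kd)$ bits. A Brascamp--Lieb inequality supplies the dependence on $n$. For nonconvex sums, we prove a direct product theorem and build a chain whose stages all reuse the same block of coordinates.

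\section{Preliminaries and Related Work}
We write $\norm\cdot$ for Euclidean and spectral norms, $\norm\cdot_F$ for the Frobenius norm, and $\ip\cdot\cdot$ for the Euclidean and Frobenius inner products. The matrix $\Lambda^kM$ of $k\times k$ minors of $M$ represents its action on the $k$-th exterior power, so $\Lambda^k(VU)=\Lambda^kV\,\Lambda^kU$. The letters $c,C,K_0$ denote positive universal constants whose values may change between occurrences. The symbols $\tO$ and $\tTheta$ suppress logarithms of all parameters, including $d$.

\subsection{Function Classes}
The class $\mathcal Q(n,d,\kappa)$ consists of the sums with $f_i(x)=\frac12x^\top H_ix-b^\top x$, where the $H_i$ are symmetric, $\norm{H_i}\le\kappa$, and $\frac1n\sum_iH_i\succeq I$. The vector $b$ is known to everyone. The target is
\begin{equation}\label{eq:lintarget}
 \E f(\hat x)-\min f\le\eps\,(f(0)-\min f).
\end{equation}
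For nonconvex sums we use the classes of~\cite{zhou} in a fixed dimension $d$. In both, the components are twice continuously differentiable, $\nabla^2f$ is $\rho$-Lipschitz, and $f(0)-\inf f\le\Delta$. The class $\Fas$ requires $\frac1n\sum_i\norm{\nabla f_i(x)-\nabla f_i(x')}^2\le L^2\norm{x-x'}^2$. Its subclass $\Fis$ requires $\norm{\nabla^2f_i(x)}\le L$ for all $i$ and $x$.

\subsection{Protocols}
\begin{definition}
A \emph{protocol} writes bits on a board that all parties see. The board and an unlimited supply of shared randomness determine who writes the next bit. That bit is an arbitrary measurable function of the board, the randomness, and the writer's component. The output is a function of the final board, called the \emph{transcript} $\Pi$, and the randomness.
\end{definition}
\begin{definition}\label{def:bb}
In a \emph{black-box protocol}, party $i$ accesses $f_i$ through at most $Q=\exp(d^{1/20})$ private adaptive queries. A query at $x$ returns $f_i(x)$ and all derivatives of $f_i$ that exist at $x$. Queries cost nothing.
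\end{definition}
Let $\Bits_\eps(\mathcal Q)$ be the least fixed bit budget with which a protocol achieves \eqref{eq:lintarget} on $\mathcal Q$. For a nonconvex class $\mathcal F$, let $\Bits_\eps(\mathcal F)$ be the least budget with which a black-box protocol achieves \eqref{eq:target} on $\mathcal F$ with probability at least $2/3$. One query reveals a quadratic component, so the two models agree on $\mathcal Q$. Our lower bounds also apply to point-to-point messages through a coordinator that produces the output, since a board can simulate them.

\subsection{Related Work}
\paragraph{Oracle lower bounds.}
Zhou and Gu~\cite{zhougu} obtained the factor $n^{3/4}\sqrt\kappa$ for linear-span methods under averaged smoothness. Zhou~\cite{zhou} treats approximate local minima and general randomized algorithms, and leaves a factor $n^{1/4}$ open under individual smoothness. These results concern a prescribed oracle and do not count bits.

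\paragraph{Communication lower bounds.}
Tsitsiklis and Luo~\cite{tl} introduced the communication complexity of convex optimization, and Korhonen and Alistarh~\cite{ka} extended their bound to many parties with point-to-point messages. Neither bound grows with $\sqrt\kappa$. Arjevani and Shamir~\cite{as} showed that $\Omega(\sqrt\kappa\log(1/\eps))$ rounds are needed under a structural assumption on local computation. Lower bounds for compressed methods likewise restrict the algorithm~\cite{huang}. The bit complexity of linear systems with integer entries is studied in~\cite{vww,ghadiri}. To our knowledge, a bound of order $d\sqrt\kappa$ for unrestricted protocols was not known even for two parties. Table~\ref{tab} summarizes the comparison.

\paragraph{Techniques.}
Giving alternate links of a chain to two parties comes from~\cite{as}. Spreading a signal over noisy components with an exact average is the idea of dense weak hiding~\cite{dwh}. Lemma~\ref{lem:share} is related to distributed data processing inequalities~\cite{bgmnw}, which assume conditionally independent inputs. Bounding conditional means through high moments follows the use of level-$k$ inequalities in communication complexity~\cite{gkkrw}, and the overall argument resembles the polynomial method~\cite{beals}. The nonconvex instance uses flat gates and radial saturation~\cite{cdhs}, scheduled disclosure~\cite{zhang,zhou}, and the weak coupling to a stiff quadratic found in the nested chain of~\cite[Section~4.1]{zhou}. Using a direct product theorem against preprocessing is standard; see~\cite{cglq}.

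\begin{table}[t]
\centering\small
\caption{Total communication for $\kappa\gtrsim\sqrt n$ (left) and $\eps\le L^2/(n\rho)$ (right), in large dimension. The first row counts real numbers. The other rows count bits.}\label{tab}
\begin{tabular}{lcc}
\toprule
Result & Linear systems & Approximate local minima\\
\midrule
Upper bounds \cite{katx,fastcubic,zhou} & $O(dn^{3/4}\sqrt\kappa\log\frac1\eps)$ & $\tO(dn^{3/4}L^{1/2}\rho^{1/4}\Delta\eps^{-7/4})$\\
Theorem~\ref{thm:upper} & $\tO(dn^{3/4}\sqrt\kappa)$ & $\tO(dn^{3/4}L^{1/2}\rho^{1/4}\Delta\eps^{-7/4})$\\
\midrule
Output length, cf.~\cite{tl} & $\Omega(d\log\frac1\eps)$ & --\\
Theorems~\ref{thm:linear} and~\ref{thm:nonconvex} & $\Omega(dn^{3/4}\sqrt\kappa\log\frac1\eps)$ & $\Omega(dn^{3/4}L^{1/2}\rho^{1/4}\Delta\eps^{-7/4})$\\
\bottomrule
\end{tabular}
\end{table}

\section{Upper Bounds}\label{sec:upper}
The known methods exchange real vectors, so we first check that logarithmically many bits per coordinate suffice. We add a small Gaussian matrix to each component Hessian. Exact products with the perturbed matrix can then be transmitted by rejection sampling, as in~\cite{harsha}, and the existing solvers run without change. Appendix~\ref{app:upper} contains the details.

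\begin{theorem}\label{thm:upper}
For $0<\eps\le1/2$, we have $\Bits_\eps(\mathcal Q(n,d,\kappa))=\tO(\min\{nd^2,\ d(n+n^{3/4}\sqrt\kappa)\})$. If $\eps\le L^2/(n\rho)$ and $\rho^{1/2}\Delta\eps^{-3/2}\ge1$, a protocol achieves \eqref{eq:target} on $\Fas$ with probability at least $2/3$ using $\tO(n^{3/4}L^{1/2}\rho^{1/4}\Delta\eps^{-7/4})$ queries and $\tO(d)$ bits per query.
\end{theorem}

\section{Lower Bound for Linear Systems}\label{sec:linear}
Section~\ref{sec:share} defines the instance and reduces $n$ parties to two. Section~\ref{sec:det} gives the determinant estimate behind both of our lower bounds, and Section~\ref{sec:adj} applies it.

\subsection{Shared Rotations}\label{sec:share}
Let $U,V$ be independent Haar matrices in $SO(D)$ if $\F=\R$, or in $U(D)$ if $\F=\C$. For $K\ge2$, put $z=1-1/K$ and $M=VU$, and define
\[
 \mathcal S(X)=\begin{pmatrix}0&X^*\\X&0\end{pmatrix},\qquad
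 A=(1+z)I-\sqrt z\,\bigl(\mathcal S(U)+\mathcal S(V^*)\bigr),\qquad
 P=\sum_{p\in\mathbb Z}z^{|p|}M^p.
\]
The unitary matrix $\mathcal M=\left(\begin{smallmatrix}0&V\\U&0\end{smallmatrix}\right)$ satisfies $A=(I-\sqrt z\mathcal M)^*(I-\sqrt z\mathcal M)$. The Poisson kernel expansion gives $A^{-1}=K\sum_{j\in\mathbb Z}z^{|j|/2}\mathcal M^j$. Hence
\begin{equation}\label{eq:A}
 \frac1{4K^2}I\preceq A\preceq4I,\qquad\text{and the top left block of }A^{-1}\text{ is }KP.
\end{equation}

Let $n\ge2$ and $m=\lfloor n/2\rfloor$. Draw independent standard Gaussian vectors $Z_1,\ldots,Z_m$ in the real Euclidean space $\F^{D\times D}$, with average $\bar Z$. Party $i\le m$ receives
\begin{equation}\label{eq:shares}
 G_i=U+\sigma(Z_i-\bar Z),\qquad H_i=(1+z)I-\frac nm\sqrt z\,\mathcal S(G_i),\qquad \sigma^2=\frac m{c_TD},
\end{equation}
where $c_T$ is the universal constant in \eqref{eq:T2}. The next $m$ parties receive independent shares of $V^*$ in the same way. If $n$ is odd, $H_n=(1+z)I$. The average of the $H_i$ is exactly $A$. The standard tail bound for the norm of a Gaussian matrix shows that
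\[
 \mathcal H=\{\max\nolimits_i\norm{H_i}\le C\sqrt n\}\qquad\text{satisfies}\qquad\Prob(\mathcal H)\ge1-ne^{-D}.
\]
For $n=2$ the noise vanishes and $H_1,H_2\succeq I/(4K^2)$.

An \emph{assisted protocol} has two additional writers, called helpers. One knows $U$ and the other knows $V$. If the parties write at most $t$ bits and the helpers at most $h$ bits, its \emph{cost} is $t/m+h$. The next lemma justifies this accounting.

\begin{lemma}\label{lem:share}
For a deterministic assisted protocol of cost $\Gamma$ and nonnegative functions $\phi_\pi$ indexed by transcripts,
$\E\phi_\Pi(U)\le2^{\Gamma}\max_\pi(\E\phi_\pi(U)^2)^{1/2}$. The same holds for $V$.
\end{lemma}

\subsection{Determinants Have Low Degree}\label{sec:det}
For a Gaussian matrix, hypercontractivity would give the next estimate with $kq$ in place of $k+q$. The improvement comes from antisymmetry and is the source of the factor $\sqrt\kappa$.

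\begin{lemma}\label{lem:minors}
If $1\le k\le D$, $q\ge2$, and $\norm{\Xi}_F\le1$, then
$(\E|\ip{\Xi}{\Lambda^kU}|^q)^{1/q}\le2\,(C(k+q)/D)^{k/2}$.
\end{lemma}

Taking $q$ proportional to $D$ and combining the two lemmas gives our main estimate.

\begin{proposition}\label{prop:det}
There is a universal $c_1\in(0,1/2)$ with the following property. Let $D\ge C$, and let an assisted protocol of cost $rD$ output $X,Y\in\F^{D\times N}$ with columns of norm at most one. Then the coefficients of $F(w)=\E\det(I-wM+YX^*)=\sum_kF_kw^k$ satisfy
\[
 |F_k|\le C\,2^Ne^{Cr}16^{-k}\qquad(1\le k\le c_1D).
\]
\end{proposition}

\subsection{The Adjugate Test}\label{sec:adj}
Let $\psi_p$ be the coefficient of $w^p$ in $\operatorname{adj}(I-wM)e_1$. By Proposition~\ref{prop:det}, the output of a protocol of cost $rD$ is almost uncorrelated with $\psi_p$ once $p\ge Cr$. The solution $Pe_1$ has correlation about $z^p$ with $\psi_p$, and $\E\norm{\psi_p}^2\le p+1$. Thus the error decays no faster than $z^{Cr}$, up to polynomial factors. Iterative refinement removes these factors. The proofs for this section are in Appendix~\ref{app:linear}.

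\begin{theorem}\label{thm:linear}
Let $n\ge2$, $0<\eps\le1/2$, and $\bar K=n^{-1/4}\sqrt\kappa\ge C$. If $d\ge C(\bar K\log(\bar K/\eps)+\log n)$, then
\[
 \Bits_\eps(\mathcal Q(n,d,\kappa))\ge c\,d\,n^{3/4}\sqrt\kappa\,\log(1/\eps).
\]
For $n=2$, this holds even when $I\preceq H_1,H_2\preceq\kappa I$.
\end{theorem}

\section{Lower Bound for Approximate Local Minima}\label{sec:nonconvex}
A nonconvex chain should force $T\asymp\rho^{1/2}\Delta\eps^{-3/2}$ successive linear solves. Putting them in orthogonal blocks would multiply the dimension by $T$ and cancel the gain. We therefore use one matrix with many right-hand sides. In this section $\F=\R$.

\subsection{Many Right-Hand Sides}
For real $M$ the determinant $\det(I-zM)$ is positive. This lets us read Proposition~\ref{prop:det} as a bound on an exponential moment.

\begin{proposition}[Direct product]\label{prop:dp}
There is a universal $c_2>0$ with the following property. Let $K\ge K_0$, $N\ge K^5$, and $D\ge N^6$. Let the columns of $B\in\R^{D\times N}$ be fixed distinct standard basis vectors. If an assisted protocol of cost at most $c_2KND$ outputs $X$ with $\norm X_F^2\le N$, then
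\[
 \Prob\bigl(\ip X{K^{-1/2}PB}\ge N/25\bigr)\le e^{-c_2N}.
\]
\end{proposition}

\subsection{A Chain That Reuses Its Coordinates}
Given $K\ge K_0$, an integer $T\ge1$, and $d\ge(nKT)^C$, set
\[
 J=\lceil d^{1/10}\rceil,\qquad D=\lfloor d/(4J)\rfloor,\qquad N_1=\lceil(KT)^3\rceil,\qquad N_0=100\,TN_1 .
\]
Then $J\ge\max\{K^5,T\}$ and $D\ge(N_0J)^6$. The variables are $u\in\R^{2D\times J}$, with top half $u^\uparrow$, a vector $v\in\R^{N_0}$, and $y_1,\ldots,y_T\in\R^D$. They occupy at most $d$ coordinates, and the rest are unused. For $\iota\in[N_0]$, let $B_\iota\in\R^{D\times J}$ contain the $\iota$-th group of $J$ standard basis vectors. Define
\[
 q_i(u,v)=\frac{K^2}2\ip u{H_iu}-\sqrt{K/J}\,\sum_\iota v_\iota\ip{B_\iota}{u^\uparrow}+\norm v^2 .
\]
In the average of the $q_i$, a unit force on $v_\iota$ moves $u^\uparrow$ to approximately $\bar a_\iota=(KJ)^{-1/2}PB_\iota$. We fix a helper protocol that publishes a matrix $a_\iota$ with $\norm{a_\iota-\bar a_\iota}_F\le1/(100T)$ using at most $CK^2TJD$ bits. To do so, the helpers truncate the series for $P$ after $O(K\log(KT))$ terms, apply their rotations in turn, and round each product to a net of mesh $(KT)^{-C}$.

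Let $\sat$ be a smooth radial $1$-Lipschitz map that is the identity on the unit ball and has constant norm, at most $2$, outside the ball of radius $2$. Its first three derivatives have dimension-free bounds. Put $\sat_R(x)=R\sat(x/R)$. Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,\frac14]$ and $\chi=1$ on $[\frac12,\infty)$. Let $\Psi$ be smooth and nondecreasing, zero on $(-\infty,\frac12]$, constant on $[3,\infty)$, and with a large constant slope on $[1,2]$.

Independently draw uniform indices $\iota_1,\ldots,\iota_T\in[N_0]$ and uniform unit vectors $\nu_1,\ldots,\nu_T\in\R^D$, called keys. Put
\[
 \xi_s=\ip{\nu_s}{\sat_{R_2}(y_s)},\qquad o_s=\chi(\xi_s-1),\qquad \chi_s=\chi\bigl(\ip{a_{\iota_s}}{\sat_2(u^\uparrow)}\bigr),
\]
with $o_0=1$ and $o_{T+1}=0$, and let $\theta=\sum_{s=1}^To_{s-1}(1-o_s)e_{\iota_s}$. The components are
\begin{equation}\label{eq:chain}
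\begin{aligned}
 f_i&=q_i(u,v)+\frac\eta8\sum_s\norm{y_s}^2-g,\\
 g&=\ip{\sat(\theta)}{\sat_{R_1}(v)}+\sum_{s=1}^T\Bigl[\Psi(\xi_s)+(o_{s+1}+\eta\,o_{s-1}\chi_s)(2+\arctan\xi_s)\Bigr],
\end{aligned}
\end{equation}
where $\eta,R_1,R_2$ are universal constants.

Progress is recorded in the variables $y_s$, which leaves $u$ free for the next solve. When stages $1,\ldots,s-1$ are open, $\theta$ selects the right-hand side $\iota_s$. Solving that system opens the gate $\chi_s$, which reveals $\nu_s$. Proposition~\ref{prop:dp} shows that this takes $\Omega(nKd)$ new bits, despite the communication in earlier stages. A stationary point must open all $T$ stages, so the total is $\Omega(nKTd)$. Appendix~\ref{app:nonconvex} proves this and rescales the instance.

\begin{theorem}\label{thm:nonconvex}
Let $n\ge2$ and $\Delta\eps^{-2}\min\{\sqrt{\rho\eps},L/\sqrt n\}\ge C$, and put
\[
 \mathcal R=\min\bigl\{n^{3/4}L^{1/2}\rho^{1/4}\Delta\eps^{-7/4},\ \sqrt n\,L\Delta\eps^{-2}\bigr\}.
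\]
For every $d\ge\mathcal R^C$, we have $\Bits_\eps(\Fis)\ge c\,d\,\mathcal R$. The bound already holds for the gradient condition in \eqref{eq:target}, and for components that are $C^\infty$ and individually $\rho$-Hessian-Lipschitz.
\end{theorem}

\section{Near-Optimal Complexity}
Putting the bounds together gives the following characterization.

\begin{theorem}\label{thm:match}
For $n\ge2$, $\kappa\ge C\sqrt n$, $d\ge C\log n$, and $0<\eps\le1/2$,
\[
 \Bits_\eps(\mathcal Q(n,d,\kappa))=\tTheta\bigl(\min\{nd^2,\ d\,n^{3/4}\sqrt\kappa\}\bigr).
\]
Under the conditions of Theorem~\ref{thm:nonconvex} with $\eps\le L^2/(n\rho)$, both $\Bits_\eps(\Fis)$ and $\Bits_\eps(\Fas)$ are
\[
 \tTheta\bigl(d\,n^{3/4}L^{1/2}\rho^{1/4}\Delta\eps^{-7/4}\bigr).
\]
\end{theorem}
\begin{proof}
Theorem~\ref{thm:upper} gives the upper bounds, and its query count is below $Q$ when $d\ge\mathcal R^C$. For the first lower bound, apply Theorem~\ref{thm:linear} with accuracy $1/2$, decreasing $\kappa$ if necessary until $\bar K\le cd/\log d$. The second is Theorem~\ref{thm:nonconvex}.
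\end{proof}

For $L^2/(n\rho)\le\eps\le L^2/\rho$, Theorem~\ref{thm:nonconvex} gives $\Omega(d\sqrt nL\Delta\eps^{-2})$ bits. Up to logarithmic factors, this is the number of coordinates transmitted by PathVR~\cite{zhou}.

\section{Conclusion}
Accelerated variance reduction uses a near-optimal number of bits for linear systems and for approximate local minima. Compression, local second-order computation, and additional interaction cannot improve the worst-case exponents. Three questions remain. The nonconvex bound assumes black-box access with subexponentially many queries, and we do not know whether it holds when each party has a complete description of its component. For convex components our bound is tight with two parties, but we do not determine the dependence on $n$. Finally, logarithmic factors separate the upper and lower bounds.

\begin{thebibliography}{99}\small
\bibitem{fastcubic} N. Agarwal, Z. Allen-Zhu, B. Bullins, E. Hazan, and T. Ma. Finding approximate local minima faster than gradient descent. STOC, 2017.
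\bibitem{katx} Z. Allen-Zhu. Katyusha X: Practical momentum method for stochastic sum-of-nonconvex optimization. ICML, 2018.
\bibitem{lazysvd} Z. Allen-Zhu and Y. Li. LazySVD: Even faster SVD decomposition yet without agonizing pain. NeurIPS, 2016.
\bibitem{as} Y. Arjevani and O. Shamir. Communication complexity of distributed convex learning and optimization. NeurIPS, 2015.
\bibitem{ball} K. Ball. Volumes of sections of cubes and related problems. Geometric Aspects of Functional Analysis, 1989.
\bibitem{barthe} F. Barthe. On a reverse form of the Brascamp--Lieb inequality. Invent. Math., 1998.
\bibitem{beals} R. Beals, H. Buhrman, R. Cleve, M. Mosca, and R. de Wolf. Quantum lower bounds by polynomials. J. ACM, 2001.
\bibitem{bgl} S. Bobkov, I. Gentil, and M. Ledoux. Hypercontractivity of Hamilton--Jacobi equations. J. Math. Pures Appl., 2001.
\bibitem{bgmnw} M. Braverman, A. Garg, T. Ma, H. Nguyen, and D. Woodruff. Communication lower bounds for statistical estimation problems via a distributed data processing inequality. STOC, 2016.
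\bibitem{cdhs} Y. Carmon, J. Duchi, O. Hinder, and A. Sidford. Lower bounds for finding stationary points I. Math. Program., 2020.
\bibitem{cglq} K.-M. Chung, S. Guo, Q. Liu, and L. Qian. Tight quantum time-space tradeoffs for function inversion. FOCS, 2020.
\bibitem{fh} W. Fulton and J. Harris. Representation Theory: A First Course. Springer, 1991.
\bibitem{gkkrw} D. Gavinsky, J. Kempe, I. Kerenidis, R. Raz, and R. de Wolf. Exponential separations for one-way quantum communication complexity, with applications to cryptography. STOC, 2007.
\bibitem{ghadiri} M. Ghadiri, Y. T. Lee, S. Padmanabhan, W. Swartworth, D. Woodruff, and G. Ye. Improving the bit complexity of communication for distributed convex optimization. STOC, 2024.
\bibitem{harsha} P. Harsha, R. Jain, D. McAllester, and J. Radhakrishnan. The communication complexity of correlation. IEEE Trans. Inf. Theory, 2010.
\bibitem{huang} X. Huang, Y. Chen, W. Yin, and K. Yuan. Lower bounds and nearly optimal algorithms in distributed learning with communication compression. NeurIPS, 2022.
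\bibitem{hr} C. Hughes and Z. Rudnick. Mock-Gaussian behaviour for linear statistics of classical compact groups. J. Phys. A, 2003.
\bibitem{ka} J. Korhonen and D. Alistarh. Towards tight communication lower bounds for distributed optimisation. NeurIPS, 2021.
\bibitem{meckes} E. Meckes. The Random Matrix Theory of the Classical Compact Groups. Cambridge University Press, 2019.
\bibitem{dwh} Y. Peng, Z. Tang, and W. Jia. Dense weak hiding: Closing complexity gaps in nonconvex and PL finite-sum optimization under individual smoothness. arXiv:2609.00045, 2026.
\bibitem{tl} J. Tsitsiklis and Z.-Q. Luo. Communication complexity of convex optimization. J. Complexity, 1987.
\bibitem{vww} S. Vempala, R. Wang, and D. Woodruff. The communication complexity of optimization. SODA, 2020.
\bibitem{zhang} H. Zhang, W. Wu, C. Zhang, Y. Li, C. Zheng, C. Fang, H. Li, and Z. Lin. Matching lower bounds for randomized first-order methods in Hessian-Lipschitz nonconvex optimization. arXiv:2610.00245, 2026.
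\bibitem{zhougu} D. Zhou and Q. Gu. Lower bounds for smooth nonconvex finite-sum optimization. ICML, 2019.
\bibitem{zhou} Q. Zhou. Near-optimal complexity of finding approximate local minima of nonconvex finite sums. arXiv:2611.05807, 2026.
\end{thebibliography}

\appendix
\section{Proof of Theorem~\ref{thm:upper}}\label{app:upper}
We use two routines from~\cite[Lemma~2 and Appendix~A.3]{zhou}, which build on~\cite{katx,lazysvd}. Let $H=\frac1n\sum_iH_i$ with $\frac1n\sum_iH_i^2\preceq L^2I$. If $H+aI\succeq\mu I$, a system with this matrix can be solved with $\tO(n+n^{3/4}\sqrt{(L+|a|)/\mu})$ products $H_iv$. A unit vector with Rayleigh quotient at most $\lambda_{\min}(H)+\xi$ can be found with $\tO(n+n^{3/4}\sqrt{L/\xi})$ products. The accuracy of the solver and the failure probabilities enter only through logarithms.

\paragraph{Transmitting products.}
Let $\tilde H_i=H_i+\zeta W_i$, where the $W_i$ are independent GOE matrices with off-diagonal variance $1/d$. We simulate products with $\tilde H_i$. By linearity, we may assume that a new query $v$ is a unit vector orthogonal to the earlier queries to party $i$. Let $O$ project onto their orthogonal complement. By symmetry, $(I-O)\tilde H_iv$ is already known. Given the past, $O\tilde H_iv$ is Gaussian with mean $OH_iv$ and known covariance $\zeta^2(O+vv^\top)/d$.

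After whitening, its mean has squared norm at most $d\omega^2$, where $\omega=\sqrt nL/\zeta$. Its density with respect to $N(0,(1+\omega^2)I)$ is therefore at most $(e(1+\omega^2))^{d/2}$. The party runs rejection sampling on a shared sequence from the latter law and writes the accepted index. Except with probability $p$, this index fits in $O(d\log(2+\omega)+\log\log(3/p))$ bits. Since $\E\norm{W_i}\le C$, an inverse-polynomial $\zeta$ makes all $\norm{\tilde H_i-H_i}$ smaller than any prescribed inverse-polynomial tolerance, with inverse-polynomial failure probability.

\paragraph{Linear systems.}
Run the solver on the $\tilde H_i$ and project its output onto the ball of radius $\norm b$, which contains the minimizer. We have $f(0)-\min f\ge\norm b^2/(2\kappa)$. Hence error $c\sqrt\eps\norm b/\kappa$ and failure probability $c\eps/\kappa^2$ imply \eqref{eq:lintarget}. Alternatively, the parties write their rounded matrices, using $\tO(nd^2)$ bits.

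\paragraph{Local minima.}
Put $\delta=\sqrt{\rho\eps}$ and $\ell=\delta/(4\rho)$. At the current point $x$, the parties publish $\tilde g$ within $\eps/2000$ of $\nabla f(x)$. Each rounds its gradient to a fine grid and writes the coordinates modulo a polynomially large integer. This determines the rounded sum, because the iterates below satisfy $\norm{\nabla f(x)}^2\le2L(\Delta+\delta\ell^2)$. They simulate a matrix $\tilde H$ within $\delta/1000$ of $\nabla^2f(x)$. For $\norm s\le\ell$ and gradient error at most $\eps/1000$, Taylor's theorem gives
\[
 f(x+s)-f(x)\le\tilde g^\top s+\tfrac12s^\top\tilde Hs+\delta\ell^2/20 .
\]
Run the eigenvector routine with $\xi=\delta/4$. If its output $v$ has $v^\top\tilde Hv\le-\delta/2$, take $s=\pm\ell v$ with $\tilde g^\top s\le0$. This decreases $f$ by at least $\delta\ell^2/5$.

Otherwise $\tilde H\succeq-\frac34\delta I$. If $\norm{\tilde g}\le\eps/2$, stop, since \eqref{eq:target} holds. If not, solve $(\tilde H+\delta I)s=-\tilde g$, absorbing a residual of norm at most $\eps/2000$ into $\tilde g$, and shorten $s$ to length $\ell$ if it is longer. Convexity gives $\tilde g^\top s+\frac12s^\top\tilde Hs\le-\delta\norm s^2/2$. A shortened step therefore decreases $f$ by at least $\delta\ell^2/5$. An unshortened step increases $f$ by at most $\delta\ell^2/20$ and gives
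\[
 \norm{\nabla f(x+s)}\le\delta\ell+\rho\ell^2/2+\eps/500\le\eps/3,
\]
so the next iteration stops or takes a curvature step. There are thus $O(\rho^{1/2}\Delta\eps^{-3/2})$ iterations. Each uses $\tO(n^{3/4}\sqrt{L/\delta})$ products, because $\delta\le L/\sqrt n$. Capping the iteration count and taking a union bound over the routines completes the proof.\qed

\section{Proofs for Section~\ref{sec:linear}}\label{app:linear}
\subsection{Standard Facts}
\begin{enumerate}
\item[(F1)] For $D\ge3$, Haar measure on $SO(D)$ or $U(D)$ satisfies a log-Sobolev inequality with constant $O(1/D)$~\cite[Chapter~5]{meckes}. Hence a function $g$ that is $\ell$-Lipschitz in Frobenius norm satisfies $\E e^{t(g-\E g)}\le e^{Ct^2\ell^2/D}$ for all real $t$. By~\cite{bgl}, there is also a universal $c_T>0$ such that every continuous $g$ satisfies
\begin{equation}\label{eq:T2}
 \E\exp\Bigl(\min_{U'}\bigl[g(U')+c_TD\norm{U-U'}_F^2\bigr]\Bigr)\le\exp(\E g(U)).
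\end{equation}
\item[(F2)] Let $Y$ be a standard Gaussian vector, and let linear maps $L_i$ satisfy $L_iL_i^*=I$ and $\sum_i\beta L_i^*L_i=I$. The geometric Brascamp--Lieb inequality~\cite{ball,barthe} states that $\E\prod_ig_i(L_iY)^\beta\le\prod_i(\E g_i(L_iY))^\beta$ for all $g_i\ge0$.
\item[(F3)] The representations $\Lambda^0,\ldots,\Lambda^D$ are irreducible and pairwise inequivalent for both $U(D)$ and $O(D)$~\cite{fh}. Their matrix entries are therefore orthogonal, and those of $\Lambda^k$ have second moment $\binom Dk^{-1}$. On $U(D)$, the Frobenius character formula gives $\E[\tr\Lambda^kM\cdot\overline{\tr M^k}]=(-1)^{k-1}$ for $1\le k\le D$. On $SO(D)$, we have $|\E\tr M^p|\le1$ for $1\le p<D/2$~\cite{hr}.
\end{enumerate}
For a vector $x$, let $\mathsf w(x)$ be the operator $\omega\mapsto x\wedge\omega$ on the exterior algebra. It has norm $\norm x$, and $\sum_l\norm{\mathsf w(e_l)^*\omega}^2=k\norm\omega^2$ for $\omega$ of degree $k$.

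\subsection{Proof of Lemma~\ref{lem:share}}
Condition on $V$ and its shares. For each of the $2^h$ possible strings of helper bits, consider the protocol that reads the helper bits from that string. The true transcript is always produced by one of these protocols, and $\phi_\pi\ge0$. It therefore suffices to treat $h=0$. The case $m=1$ follows by summing over the at most $2^t$ transcripts, so let $m\ge2$.

The transcripts partition the possible inputs $(G_1,\ldots,G_m)$ into at most $2^t$ product sets $\prod_iE_i^\pi$. Put $\beta=1-1/m$ and $Y_i=Z_i-\bar Z$. The tuple $(Y_i)$ is a standard Gaussian vector in the subspace $\{\sum_iY_i=0\}$, and the maps $(Y_j)_j\mapsto Y_i/\sqrt\beta$ satisfy the hypotheses of (F2). Define
\[
 p_\pi(U)=\Prob(\Pi=\pi\mid U),\qquad q_\pi(U')=\prod_{i=1}^m\Prob(U'+\sigma Y_i\in E_i^\pi).
\]
The second expression is the law of the transcript under independent inputs, so $\sum_\pi q_\pi(U')=1$.

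Fix $U,U'$ and put $a=(U'-U)/\sigma$. With real inner products, $\prod_ie^{\ip a{Y_i}}=1$. Apply (F2) to the functions $\mathbf 1\{U+\sigma Y_i\in E_i^\pi\}e^{\ip a{Y_i}/\beta}$. Since $Y_i\sim N(0,\beta I)$, the $i$-th function has mean $e^{\norm a_F^2/(2\beta)}\Prob(U'+\sigma Y_i\in E_i^\pi)$. Consequently,
\[
 p_\pi(U)^2\le e^{m\norm a_F^2}q_\pi(U')^{2\beta}=e^{c_TD\norm{U-U'}_F^2}\,q_\pi(U')^{2\beta}.
\]
The function $q_\pi$ is either identically zero or positive and continuous. In the latter case, minimize over $U'$ and apply \eqref{eq:T2} with $g=2\beta\log q_\pi$. Jensen's inequality then gives $(\E p_\pi^2)^{1/2}\le(\E q_\pi)^\beta$. By Cauchy--Schwarz and H\"older's inequality,
\[
 \E\phi_\Pi(U)\le\max_\pi(\E\phi_\pi^2)^{1/2}\sum_\pi(\E q_\pi)^{1-1/m}\le2^{t/m}\max_\pi(\E\phi_\pi^2)^{1/2}.
\]
The argument for $V$ is identical.\qed

\subsection{Proof of Lemma~\ref{lem:minors}}
Let $G$ be a standard Gaussian matrix with rows $g_i$. Then $\ip\Xi{\Lambda^kG}=\sum_{|I|=k}\ip{\Xi_I}{\bigwedge_{i\in I}g_i}$, where $\sum_I\norm{\Xi_I}^2\le1$. Color the rows independently with $k$ equally likely colors. A given $I$ receives all colors with probability $k!/k^k\ge e^{-k}$. By the triangle inequality in $L^q$, we lose a factor of at most $e^k$ by fixing disjoint color classes $S_1,\ldots,S_k$ and bounding
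\[
 \sum_{i_1\in S_1,\ldots,i_k\in S_k}\ip{\Omega_{i_1\cdots i_k}}{g_{i_1}\wedge\cdots\wedge g_{i_k}},\qquad
 \norm\Omega^2:=\sum\norm{\Omega_{i_1\cdots i_k}}^2\le1 .
\]
This equals a sum of the same form over $k-1$ classes, with coefficients
\[
 \Omega'_{i_2\cdots i_k}=\sum_{i\in S_1}\mathsf w(g_i)^*\Omega_{i\,i_2\cdots i_k}.
\]
The map $(g_i)_{i\in S_1}\mapsto\Omega'$ is real-linear. Its operator norm is at most $\norm\Omega$, by $\norm{\mathsf w(g_i)}=\norm{g_i}$ and Cauchy--Schwarz. Also $\E\norm{\Omega'}^2\le2k\norm\Omega^2$. Gaussian concentration gives $(\E\norm{\Omega'}^q)^{1/q}\le C\sqrt{k+q}\,\norm\Omega$. The classes are independent, so $k$ conditional applications yield
\begin{equation}\label{eq:gauss}
 (\E|\ip\Xi{\Lambda^kG}|^q)^{1/q}\le(C(k+q))^{k/2}.
\end{equation}

Now write $G=U|G|$. Here $U$ is Haar on $O(D)$ or $U(D)$ and independent of $|G|=(G^*G)^{1/2}$. The law of $|G|$ is invariant under conjugation, so $\E\Lambda^k|G|=\alpha_kI$ by (F3). Maclaurin's and Jensen's inequalities give
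\[
 \alpha_k=\E\tr\Lambda^k|G|\Big/\binom Dk\ge\exp\Bigl(\frac kD\,\E\log|\det G|\Bigr)\ge(cD)^{k/2}.
\]
The last step uses that $|\det G|^2$ is a product of chi-square variables with at least $1,\ldots,D$ degrees of freedom, and that $\E\log\chi^2_j\ge\log j-C$. Finally, $\E[\Lambda^kG\mid U]=\alpha_k\Lambda^kU$, so the lemma follows from \eqref{eq:gauss} by conditional Jensen. Restricting from $O(D)$ to $SO(D)$ multiplies a moment by at most $2$.\qed

\subsection{Proof of Proposition~\ref{prop:det}}
By averaging, we may fix the shared randomness. The event $\{\Pi=\pi\}$ is the intersection of an event about $U$ and its shares with an event about $V$ and its shares. Hence $U$ and $V$ are independent given $\Pi$. Put $\bar U_k=\E[\Lambda^kU\mid\Pi]$, and define $\bar V_k$ likewise.

For each $\pi$, choose $\Xi_\pi$ with $\norm{\Xi_\pi}_F=1$ and $\ip{\Xi_\pi}{\bar U_k}=\norm{\bar U_k}_F$ on $\{\Pi=\pi\}$. Let $\phi_\pi=|\ip{\Xi_\pi}{\Lambda^kU}|$ and $q=c_1D\ge2$. Apply Lemma~\ref{lem:share} to $\phi_\pi^q$, and then Lemma~\ref{lem:minors}. For $k\le c_1D$ and small enough $c_1$,
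\begin{equation}\label{eq:condminor}
\begin{aligned}
 \E\norm{\bar U_k}_F^2\le(\E\phi_\Pi^q)^{2/q}&\le2^{2r/c_1}\max_\pi(\E\phi_\pi^{2q})^{1/q}\\
 &\le4\cdot2^{2r/c_1}(3Cc_1)^k\le4\cdot2^{2r/c_1}16^{-k}.
\end{aligned}
\end{equation}
The same bound holds for $\bar V_k$.

Expanding on decomposable vectors shows that
\[
 \Lambda^k(W+yx^*)=\Lambda^kW+\mathsf w(y)\,\Lambda^{k-1}W\,\mathsf w(x)^*.
\]
Apply this identity to each pair of columns of $Y$ and $X$, and use $\det(I+W)=\sum_k\tr\Lambda^kW$ and cyclicity of the trace. The coefficient of $w^k$ in $\det(I-wM+YX^*)$ becomes $(-1)^k\tr(\Lambda^kV\,\Lambda^kU\,\mathcal O_k)$. Here $\mathcal O_k$ depends only on $X,Y$ and is a sum of $2^N$ contractions. The conditional mean of this coefficient is at most $2^N\norm{\bar V_k}_F\norm{\bar U_k}_F$ in absolute value. Cauchy--Schwarz and \eqref{eq:condminor} finish the proof.\qed

\subsection{Proof of Theorem~\ref{thm:linear}}
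In this subsection $\F=\C$.
\begin{lemma}\label{lem:accurate}
Let $K\ge K_0$, $\lambda\ge\log K$, and $D\ge CK\lambda$. If an assisted protocol outputs $\hat x$ with $\norm{\hat x}\le2K$ and $\E\norm{\hat x-Pe_1}^2\le e^{-16\lambda}$, then its cost is at least $cDK\lambda$.
\end{lemma}
\begin{proof}
Let $p=\lceil K\lambda\rceil\le c_1D$. The coefficient of $w^p$ in $\operatorname{adj}(I-wM)e_1$ is
\[
 \psi_p=\sum_{k=0}^p(-1)^k(\tr\Lambda^kM)\,M^{p-k}e_1 .
\]
By cofactor expansion, its first entry is a signed sum of $\binom{D-1}p$ distinct minors of order $p$. Every other entry is a signed sum of $\binom{D-2}{p-1}$ such minors. As $M$ is Haar, (F3) gives $\E\norm{\psi_p}^2=(1-p/D)(p+1)$.

Invariance under $M\mapsto e^{\mathrm it}M$ gives $\E[(M^je_1)^*\psi_p]=0$ for all integers $j\ne p$. Invariance under conjugation and (F3) give
\[
 \E[(M^pe_1)^*\psi_p]=\frac1D\sum_{k=0}^p(-1)^k\,\E\bigl[\tr\Lambda^kM\cdot\overline{\tr M^k}\bigr]=1-\frac pD .
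\]
Thus $\E[(Pe_1)^*\psi_p]\ge z^p/2$.

On the other hand, $x^*\operatorname{adj}(I-wM)e_1=\det(I-wM+e_1x^*)-\det(I-wM)$. If the cost is $rD$, Proposition~\ref{prop:det} with $X=\hat x/(2K)$ and with $X=0$ gives $|\E\hat x^*\psi_p|\le CKe^{Cr}16^{-p}$. Therefore
\[
 z^p/2\le e^{-8\lambda}\sqrt{p+1}+CKe^{Cr}16^{-p}.
\]
Since $z^p\ge e^{-4\lambda}$, the first term on the right is at most $z^p/4$. It follows that $r\ge cp$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Take $K=c\bar K$, $D=\lfloor d/4\rfloor$, and $\lambda=\log(K/\eps)$. Regard Hermitian matrices as real symmetric matrices, and pad with an identity block. On $\mathcal H$, the matrices $4K^2H_i$ define an instance of $\mathcal Q(n,d,\kappa)$. For $n=2$, they also satisfy $4K^2H_i\succeq I$. A protocol with $t$ bits that achieves \eqref{eq:lintarget} therefore provides a routine with
\[
 \E\norm{\mathrm{Solve}(b)-A^{-1}b}_A^2\le\eps\norm{A^{-1}b}_A^2
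\]
for all public $b$ and all inputs in $\mathcal H$. Here $\norm x_A^2=x^*Ax$.

Let $b=(e_1,0)/K$ and $x_\star=A^{-1}b$. By \eqref{eq:A}, the top half of $x_\star$ is $Pe_1$, and $\norm{x_\star}_A\le2$. Start from $x_0=0$. In round $j$, the helpers publish $\mathcal S(U)x_j$ and $\mathcal S(V^*)x_j$ with error at most $e^{-20\lambda}\norm{x_j}$. Using a net of the unit ball, this takes $CD\lambda$ bits. It gives a public approximation $b_j$ of $b-Ax_j$, and we set $x_{j+1}=x_j+\mathrm{Solve}(b_j)$.

For a fixed input in $\mathcal H$, let $\mathsf e_j^2=\E\norm{x_j-x_\star}_A^2$. Minkowski's inequality and \eqref{eq:A} give
\[
 \mathsf e_{j+1}\le\sqrt\eps\,\mathsf e_j+16K^2e^{-20\lambda}(2+\mathsf e_j),\qquad \mathsf e_0\le2 .
\]
After $j_\star=\lceil20\lambda/\log(1/\eps)\rceil$ rounds, $\mathsf e_{j_\star}\le3e^{-10\lambda}$. Let $\hat x$ be the projection of the top half of $x_{j_\star}$ onto the ball of radius $2K$, which contains $Pe_1$. Since $D\ge C(K\lambda+\log n)$,
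\[
 \E\norm{\hat x-Pe_1}^2\le36K^2e^{-20\lambda}+16K^2ne^{-D}\le e^{-16\lambda}.
\]
Lemma~\ref{lem:accurate} yields $j_\star(t/m+CD\lambda)\ge cDK\lambda$. As $j_\star=O(\log K)$, the helpers account for at most half of the right side when $K\ge K_0$. Hence $t\ge c\,mDK\log(1/\eps)$.
\end{proof}

\section{Proofs for Section~\ref{sec:nonconvex}}\label{app:nonconvex}
\subsection{Typical Rotations}
Write $R_w=(I-wM)^{-1}$.
\begin{lemma}\label{lem:typical}
Let $K,N,D,B$ be as in Proposition~\ref{prop:dp}. There is an event $\mathcal G$ of probability at least $1-e^{-cN^2}$ on which
\[
 \norm{B^\top PB-I}\le\frac1K,\qquad \norm{K^{-1}B^\top P^2B-I}\le\frac1{10},\qquad
 \norm{R_wB}^2\le\frac2{1-|w|^2}\quad(|w|\le z).
\]
Moreover, $\E|\det(I-wM)|^2\le2/(1-|w|^2)$ for $|w|<1$, and $\Prob(\det(I-zM)\le e^{-N/K})\le e^{-N}$.
\end{lemma}
\begin{proof}
Each entry of $M^p$ is $p$-Lipschitz in $M$. For $1\le p\le K^2$, its mean is at most $1/D$ in absolute value, by conjugation invariance and (F3). By (F1) and a union bound, all entries of these matrices $B^\top M^pB$ are at most $K^{-3}/N$ in absolute value, except with probability
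\[
 2K^2N^2\exp\bigl(-cD/(K^{10}N^2)\bigr)\le e^{-cN^2}.
\]
Call this event $\mathcal G$. On it, $\norm{B^\top M^pB}\le K^{-3}$ for $1\le|p|\le K^2$. The three bounds follow from the definition of $P$ and the expansions
\begin{align*}
 (1-|w|^2)R_w^*R_w&=I+\sum_{p\ge1}(w^pM^p+\bar w^pM^{-p}),\\
 P^2&=\sum_{p\in\mathbb Z}z^{|p|}\Bigl(|p|+\frac{1+z^2}{1-z^2}\Bigr)M^p .
\end{align*}
Indeed, the terms with $|p|>K^2$ contribute $O(K^3e^{-K})$, and the constant term of $P^2/K$ is $1-O(1/K)$.

The second moment bound follows from the orthonormality of the characters $\tr\Lambda^kM$ on $O(D)$. Finally, $\det(I-zM)$ is positive, and its logarithm $g$ is $K\sqrt D$-Lipschitz. By (F3), $\E e^g=1+(-z)^D\ge1/2$, so (F1) gives $\E g\ge-CK^2$. Applying (F1) again gives $\Prob(g\le-N/K)\le\exp(-cN^2/K^4)\le e^{-N}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:dp}}
We have $P=R_z+R_z^\top-I$ and $K^{-1/2}|\ip XB|\le N/\sqrt K$. It therefore suffices to bound the probability of
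\[
 \mathcal E=\{\ip X{K^{-1/2}R_zB}\ge N/75\}
\]
and of the corresponding event for $R_z^\top$. The second event is treated in the same way, because $M^\top$ is Haar and transposing the determinant in Proposition~\ref{prop:det} only interchanges $X$ and $Y$.

Delete the singular values of $X$ that exceed $300$, and divide the result by $300$ to obtain $X'$ with $\norm{X'}\le1$. The deleted part has nuclear norm at most $N/300$. On $\mathcal G$, we have $\norm{K^{-1/2}R_zB}\le\sqrt2$. Hence $W=K^{-1/2}X'^\top R_zB$ has $\norm W\le\sqrt2$ on $\mathcal G$, and $\tr W\ge\alpha N$ on $\mathcal E\cap\mathcal G$, where $\alpha=1/45000$. Put $\tau=\alpha/4$ and $\beta=\alpha^2/8$, and define
\begin{align*}
 F(w)&=\E\det\bigl(I-wM+\tau K^{-1/2}BX'^\top\bigr)\\
 &=\E\bigl[\det(I-wM)\det\bigl(I+\tau K^{-1/2}X'^\top R_wB\bigr)\bigr].
\end{align*}
For $|w|\le\sqrt z$, the last determinant is at most $(1+2K)^N$ in absolute value. By Cauchy--Schwarz and Lemma~\ref{lem:typical}, on this disc
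\begin{equation}\label{eq:crude}
 |F(w)|\le2\sqrt K(1+2K)^N,
\end{equation}
and the contribution of $\mathcal G^c$ to $F(w)$ is at most $1$ in absolute value.

\paragraph{Lower estimate.}
At $w=z$, both determinants are positive on $\mathcal G$. On $\mathcal E\cap\mathcal G$, we have $\log\det(I+\tau W)\ge\tau\alpha N-2\tau^2N=\beta N$. Therefore
\begin{equation}\label{eq:Flow}
 F(z)\ge e^{\beta N-N/K}\bigl(\Prob(\mathcal E\cap\mathcal G)-e^{-N}\bigr)-1 .
\end{equation}

\paragraph{Upper estimate.}
Let $a=128/\beta^2$, $\varrho=1-a/K$, and $k_0=\lfloor\beta KN/(16a)\rfloor$. We split $F(z)=\sum_kF_kz^k$ into three ranges.

For $|w|=\varrho$, Lemma~\ref{lem:typical} gives $\norm{K^{-1/2}R_wB}\le\sqrt{2/a}=\beta/8$ on $\mathcal G$. Thus $|F(w)|\le\sqrt{2K}e^{\beta N/8}+1$. Since $\varrho^{-k_0}\le e^{\beta N/8}$, Cauchy's estimate yields
\[
 \sum_{k\le k_0}|F_k|\le C(k_0+1)\sqrt K\,e^{\beta N/4}.
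\]
For $k_0<k\le c_1D$, Proposition~\ref{prop:det} bounds the sum of the $|F_k|$ by $C2^Ne^{Cc_2KN}16^{-k_0}$. This is at most $1$ when $c_2$ is small and $K_0$ is large. For $k>c_1D$, Cauchy's estimate and \eqref{eq:crude} give $|F_k|z^k\le2\sqrt K(1+2K)^Nz^{k/2}$. These terms sum to at most $1$, because $D\ge N^6$.

Altogether $F(z)\le e^{\beta N/2}$, and \eqref{eq:Flow} gives $\Prob(\mathcal E)\le e^{-\beta N/4}$. Adding the two events and decreasing $c_2$ proves the proposition.\qed

\subsection{Membership and Stationarity}
Let $\mathcal G$ be the event of Lemma~\ref{lem:typical} for $B=[B_1,\ldots,B_{N_0}]$. Call the instance \eqref{eq:chain} \emph{regular} if $\mathcal G$ and $\mathcal H$ hold and the $\iota_s$ are distinct. This has probability at least $0.99$. On $\mathcal G$, we have $0.9\le\norm{\bar a_\iota}_F^2\le1.1$ for all $\iota$.

\begin{lemma}\label{lem:chain}
The constants can be chosen so that every regular instance satisfies
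\[
 \norm{\nabla^2f_i}\le C\sqrt nK^2,\qquad \norm{\nabla^3f_i}\le C,\qquad f(0)-\inf f\le CT,
\]
and so that $\norm{\nabla f}<\eta/4$ implies $\xi_T>2$.
\end{lemma}
\begin{proof}
We choose $R_1$, $\Psi$, $\eta$, and $R_2$ in this order.

\emph{The quadratic part.}
Let $q$ be the average of the $q_i$. Put $Ev=J^{-1/2}\sum_\iota v_\iota(B_\iota,0)$ and $\mathcal T=K^{-3/2}A^{-1}E$. By \eqref{eq:A}, $(\mathcal Te_\iota)^\uparrow=\bar a_\iota$ and $\norm{K^{-1}E^*A^{-1}E-I}\le\norm{B^\top PB-I}\le1/K$. Completing the square gives
\[
 q(u,v)=\frac{K^2}2\norm{u-\mathcal Tv}_A^2+\frac12v^\top\Sigma v,\qquad\norm{\Sigma-I}\le\frac1K .
\]
Since $A^{-2}\preceq4K^2A^{-1}$, we have $\norm{\mathcal T}\le3$. Together with $K^2A\succeq I/4$, this gives $\nabla^2q\succeq c_qI$ for a universal $c_q>0$. Take $R_1=3/c_q$.

\emph{Derivatives and gap.}
The map $e_s\mapsto a_{\iota_s}$ has norm at most $\norm{\mathcal T}+1$. Thus at any point, only a bounded number of the gates $\chi_s$ have argument at least $1/4$, and the others vanish nearby. The terms of $g$ that contain a gate therefore have bounded derivatives of orders $1$ to $3$, and $\norm{\nabla_ug}\le C\eta$.

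Each remaining summand, and each coordinate of $\theta$, depends on at most two adjacent blocks $y_s$. Using $\sum_s\norm{h_s}^3\le\norm h^3$, we see that the second and third derivatives of $g$ are bounded independently of $T$. The bound on $\nabla^2f_i$ now follows from $\mathcal H$. The gap bound follows from $q\ge0$ and $|g|\le CT$.

\emph{The keys at a stationary point.}
Suppose that $\norm{\nabla f}<\eta/4$, and write $\partial_sg=\partial g/\partial\xi_s$. For $\eta\le1$, the difference $\partial_sg-\Psi'(\xi_s)$ is bounded by a constant depending only on $R_1$. Choose the slope of $\Psi$ so that $\partial_sg\ge1$ whenever $\xi_s\in[1,2]$. The equation for $y_s$ gives $\norm{y_s}\le C/\eta$, and we take $R_2$ larger than this. Then $\sat_{R_2}$ is the identity near $y_s$, and
\begin{equation}\label{eq:key}
 |\partial_sg-\eta\xi_s/4|<\eta/4 .
\end{equation}
In particular, no $\xi_s$ lies in $[1,2]$. So every $o_s$ is $0$ or $1$ and is locally constant.

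Suppose that $o_s=0$ and $o_{s+1}+\eta o_{s-1}\chi_s\ge\eta$. Then $\xi_s<1$, and
\[
 \partial_sg-\frac{\eta\xi_s}4\ge\eta\Bigl(\frac1{1+\xi_s^2}-\frac{\xi_s}4\Bigr)\ge\frac\eta4,
\]
which contradicts \eqref{eq:key}. Hence $o_s=0$ implies $o_{s+1}=0$ and $o_{s-1}\chi_s<1$.

\emph{The first closed stage.}
If some $o_s$ vanishes, take the least such $s$. Then $\theta=e_{\iota_s}$ and $\chi_s<1$. The equations for $(u,v)$ give $\norm{\nabla q}\le1+C\eta\le2$, so $\norm v<R_1$. It follows that $\nabla q=(0,e_{\iota_s})+O(\eta)$, and therefore
\[
 u=\mathcal T\Sigma^{-1}e_{\iota_s}+O(\eta),\qquad u^\uparrow=\bar a_{\iota_s}+O(\eta+1/K).
\]
For small $\eta$ and large $K_0$, this gives $\norm{u^\uparrow}_F<2$ and $\ip{a_{\iota_s}}{u^\uparrow}\ge1/2$. Then $\chi_s=1$, a contradiction. Hence $o_T=1$ and $\xi_T>2$.
\end{proof}

\subsection{Scheduled Disclosure}
\begin{lemma}\label{lem:phases}
Let $t_0=\lfloor c_2mKJD/4\rfloor$. On the random instance \eqref{eq:chain}, a black-box protocol with at most $Tt_0$ bits outputs a point with $\xi_T>2$ with probability at most $1/10$.
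\end{lemma}
\begin{proof}
Fix the shared randomness, and enforce the bit and query budgets on all inputs. Divide the run into $T$ phases of $t_0$ bits. We may assume that a party makes its queries just before it writes, so each query belongs to a phase.

Define a \emph{censored run} as follows. Queries in phase $s$ are answered from \eqref{eq:chain} with $\chi_s$ replaced by zero, and with $o_j$ and $\Psi(\xi_j)$ replaced by zero for all $j\ge s$. The censored function of party $i$ depends only on $H_i$, on $\iota_1,\ldots,\iota_s$, and on $(\nu_j,a_{\iota_j})$ for $j<s$. Call a query in phase $s$ \emph{safe} if
\[
 \xi_j<\tfrac12\ \text{ for all }j\ge s,\qquad\text{and}\qquad\ip{a_{\iota_s}}{\sat_2(u^\uparrow)}<\tfrac14 .
\]
The censored and true functions agree near a safe query. So if every query of the censored run is safe, the two runs coincide. We now work with the censored run.

\emph{Keys.}
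The first $s$ phases are independent of $\nu_s,\ldots,\nu_T$, and the output is independent of $\nu_T$. Since $\sat_{R_2}$ is bounded, concentration on the sphere applies to each query. Except with probability $(nQ+1)Te^{-cD}$, all queries satisfy the first safety condition and the output has $\xi_T<1/2$.

\emph{Gates.}
Fix $s$, all keys, and $\iota_1,\ldots,\iota_{s-1}$. Call $\iota\in[N_0]$ \emph{easy} if phase $s$, run with $\iota_s=\iota$, contains a query that violates the second safety condition. The set of easy indices is determined by $U$, $V$, and the shares. We show that it is small.

Fix $N_1$ distinct indices. For each of them, fix a party and a query number in $[Q]$. Consider the following assisted protocol.
\begin{enumerate}
\item Run phases $1,\ldots,s-1$, with the helpers publishing $a_{\iota_j}$ after phase $j$. Each party can compute its own censored replies.
\item For each chosen $\iota$, restart from the end of step 1 and run phase $s$ with $\iota_s=\iota$. The chosen party then publishes a matrix $x_\iota$ with $\norm{x_\iota}_F\le4$ that is within $1/100$ of $\sat_2(u^\uparrow)$ at its chosen query. If there is no such query, it publishes zero.
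\item Output $X=\frac{\sqrt J}4[x_\iota]_\iota$, which has $N=N_1J$ columns and satisfies $\norm X_F^2\le N$.
\end{enumerate}
Publishing $x_\iota$ takes $CJD$ bits. Since $N_1\ge(KT)^3$ and $K\ge K_0$, the total cost is at most
\[
 CK^2T^2JD+N_1\bigl(t_0/m+CJD\bigr)\le c_2KND .
\]
Suppose that $\mathcal G$ holds and that every chosen query violates the second safety condition. Then $\ip{\bar a_\iota}{x_\iota}\ge\frac14-\frac4{100}-\frac{1.1}{100}>\frac4{25}$ for each chosen $\iota$. Hence $\ip X{K^{-1/2}P[B_\iota]_\iota}\ge N/25$. By Proposition~\ref{prop:dp}, this has probability at most $e^{-c_2N_1J}$.

There are at most $(N_0nQ)^{N_1}$ choices, and $\log(N_0nQ)\le c_2J/2$ because $J\ge d^{1/10}$. The probability that $\mathcal G$ holds and at least $N_1$ indices are easy is therefore at most $e^{-c_2J/2}$. The index $\iota_s$ is independent of the easy set. So the probability that $\mathcal G$ holds and $\iota_s$ is easy is at most $N_1/N_0+e^{-c_2J/2}\le1/(50T)$. Summing over $s$, and adding $\Prob(\mathcal G^c)$ and the failure probability for the keys, proves the lemma.
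\end{proof}

\subsection{Proof of Theorem~\ref{thm:nonconvex}}
Replace $f_i$ by $\gamma\ell^2f_i(\cdot/\ell)$, where
\[
 \gamma=c''\min\Bigl\{\sqrt{\rho\eps},\frac L{\sqrt n}\Bigr\},\qquad \ell=\frac{8\eps}{\eta\gamma},\qquad
 K=c'\Bigl(\frac L{\sqrt n\,\gamma}\Bigr)^{1/2},\qquad T=\Bigl\lfloor\frac{c'\Delta\gamma}{\eps^2}\Bigr\rfloor .
\]
By Lemma~\ref{lem:chain}, a regular instance now has component smoothness at most $C\gamma\sqrt nK^2$, component Hessian-Lipschitz constant at most $C\gamma/\ell$, and gap at most $C\gamma\ell^2T$. Choose $c'$ small enough that the first is at most $L$ and the third is at most $\Delta$. Then choose $c''$ small enough that the second is at most $\rho$ and $K\ge K_0$. The gap hypothesis gives $T\ge1$. Also $nKT\asymp\mathcal R$, so $d\ge\mathcal R^C$ gives the required dimension.

Every regular instance thus belongs to $\Fis$, and each of its points with gradient norm at most $\eps$ corresponds to a point with $\xi_T>2$. A protocol that succeeds with probability $2/3$ on $\Fis$ outputs such a point with probability at least $0.66$. By Lemma~\ref{lem:phases}, it uses more than $Tt_0\ge c\,d\,nKT\ge c\,d\,\mathcal R$ bits.\qed

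\end{document}
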